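# Regular intersections in the N-membrane problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all free boundaries of the $N$-membrane problem are $C^{1,\log}$ hypersurfaces near a regular intersection point, for every $N$ and every dimension $d$. For $N\ge3$ this was known only when $N=3$ or $d=2$. We allow arbitrary weights and Hölder continuous forces. We also show that the modulus is optimal for each free boundary, and that positive density of the total contact set implies regularity.

## 1. Introduction

Fix $N\ge2$, $d\ge2$ and weights $\omega_i>0$. We study minimizers of
$$\int\sum_{i=1}^N\omega_i\Big(\tfrac12|\nabla u_i|^2+f_iu_i\Big)\qquad\text{subject to}\quad u_1\ge\dots\ge u_N,$$
and their free boundaries $\Gamma_k=\partial\{u_k>u_{k+1}\}$. The force $f\in C^\alpha$ is assumed *admissible*: $f_k-f_{k+1}\ge\lambda>0$ and $f_1-f_N\le1/\lambda$. Subtracting weighted averages, we assume $\sum\omega_iu_i=\sum\omega_if_i=0$.

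Constants $c,C$ are *universal*, meaning that they depend only on $d,N,\omega,\lambda,\alpha$. We write $x=(x',x_d)$ and $u_r(x)=r^{-2}u(rx)$. The sup norm on $B_1$ is $\|\cdot\|$, and the $C^\alpha$ seminorm on $B_1$ is $[\cdot]$. Since the results are interior, we assume that minimizers in a ball are continuous up to its boundary. Put
$$p_e(x)=\tfrac12\big((x\cdot e)^+\big)^2f(0)\quad(|e|=1),\qquad \sigma_\eta(r)=\frac1{\eta^{-1}+\log(1/r)}.$$
The origin is a *regular point* if $0\in\bigcap_k\Gamma_k$ and $u_{r_j}\to p_e$ for some $e$ and some $r_j\to0$. Other regular points are defined by translation.

### Previous results

The case $N=2$ is the classical obstacle problem [C]. For general $N$, existence and $W^{2,p}$ regularity are due to Chipot and Vergara-Caffarelli [CV]. Savin and Yu proved $C^{1,1}$ regularity and classified the planar blow-ups [SY1]. They then proved that the $\Gamma_k$ are $C^{1,\log}$ near a regular point in two cases:

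* $N=3$ and any $d$, with unit weights and $f=(1,0,-1)$ [SY2]. There they also show that the modulus is optimal, and describe the case $N\ge4$ as out of reach.
* $d=2$ and any $N$, with arbitrary weights and constant forces [SY3]. That paper also proves uniqueness of all planar blow-ups. It relies on the classification of planar cones.

To my knowledge these are the best results available; see also the recent account in [Ma, §1.2].

### New results

**Theorem 1.** *Let $N\ge2$ and $d\ge2$. There are universal $\eta_0,C$ with the following property. Let $u$ be a minimizer in $B_1$ with*
$$\|u-p_{e_d}\|\le\eta,\qquad[f]\le\eta^3,\qquad0<\eta\le\eta_0 .$$
*Then in $Z=\{|x'|<\frac14,\ |x_d|<\frac14\}$ we have $\{u_k>u_{k+1}\}=\{x_d>g_k(x')\}$ for every $k$, where*
$$|\nabla g_k|\le C\eta,\qquad|\nabla g_k(x')-\nabla g_k(y')|\le C\sigma_\eta(|x'-y'|).$$
*Every $x_0\in Z\cap\bigcap_k\Gamma_k$ is regular. At $x_0$ the $\Gamma_k$ have a common normal $\nu$, and*
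$$\big|u(x_0+x)-\tfrac12((x\cdot\nu)^+)^2f(x_0)\big|\le C|x|^2\sigma_\eta(|x|)\qquad(|x|\le\tfrac12).$$

The hypothesis holds, after rotating and rescaling, at every regular point.

**Theorem 2 (sharpness).** *Let $0$ be a regular point with normal $\nu$. Exactly one of the following holds as $r\to0$.*

* **(F)** *$\|u_r-p_\nu\|=O(r^{\alpha_0})$, with $\alpha_0>0$ universal.*
* **(S)** *$\|u_r-p_\nu\|$ is comparable to $1/|\log r|$, and for every $k$ we have $\sup_{\Gamma_k\cap B_r}x\cdot\nu\ge cr/|\log r|$.*

*Case (S) occurs for all $N\ge3$, all $d\ge2$, all weights and all constant admissible forces.*

**Theorem 3 (density criterion).** *If $0\in\bigcap_k\Gamma_k$, then either $0$ is regular or $\{u_1=\dots=u_N\}$ has density zero at $0$.*

We also answer a question left open in [SY2, §2].

**Theorem 4.** *Let $N=3$, $\omega_i=1$ and $f=(1,0,-1)$. In every dimension, each 2-homogeneous solution with $0\in\Gamma_1\cap\Gamma_2$ is of one of the four types of [SY2]: stable half-space, unstable half-space, hybrid or parabola.*

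Regularity near non-regular intersection points is not studied here.

### Method and credits

Near a regular point, $u\approx p_{e_d}+x_d^+(b+Ax')$. If $b$ is significant, the free boundaries separate and we can reduce $N$. Otherwise we show that $|A|$ decreases by $c|A|^2$ from one scale to the next. The key new ingredient is the sign in Lemma 3.2. It comes from a spectral representation of one-dimensional solutions and a Perron–Frobenius argument.

The alternative between separation and improvement follows [SY2], and our partial sums $U_k$ generalize the pair $(u_1,-u_3)$ used there. The one-dimensional family, its error function, the approximate solutions of §7, and the subharmonicity of the squared distance between two solutions appear in [SY3]. Tracking a projection onto quadratic polynomials is in the spirit of [ASW]. The comparison of modes is in the spirit of [MZ].

## 2. Preliminaries

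Give $V=\{z\in\mathbb R^N:\sum\omega_iz_i=0\}$ the inner product $\langle z,z'\rangle=\sum\omega_iz_iz_i'$. For $1\le k\le N-1$ let
$$\ell_k(z)=z_k-z_{k+1},\qquad m_k(z)=\sum_{i\le k}\omega_iz_i,$$
and set $m_0=m_N=0$. Then
$$\langle z,z'\rangle=\sum_km_k(z)\ell_k(z'),\qquad\ell_k=\frac{m_k-m_{k-1}}{\omega_k}+\frac{m_k-m_{k+1}}{\omega_{k+1}}.\tag{2.1}$$
The constraint cone is $K=\{\ell_k\ge0\ \forall k\}$, and its dual is $K^*=\{m_k\ge0\ \forall k\}$. Every $m_k$ is strictly positive on $K\setminus\{0\}$. We write
$$v_k=\ell_k(u),\qquad U_k=m_k(u),\qquad F_k=m_k(f)>0.$$
Applying the second identity of (2.1) to $z-sf$ gives:
$$\text{if }s=\max_j\frac{m_j(z)}{F_j}>0\text{ is attained at }j=k,\text{ then }\ell_k(z)\ge s\,\ell_k(f)>0.\tag{2.2}$$

For $S\subset\{1,\dots,N-1\}$ let $P_S$ be the orthogonal projection onto $V_S=\{\ell_k=0\ \forall k\notin S\}$. It cuts the indices into blocks after each $k\in S$ and takes the weighted average on each block. Hence
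$$P_SK\subset K,\qquad(I-P_S)K\subset K^*,\qquad\ell_k(P_Sf)\ge\lambda\quad(k\in S).\tag{2.3}$$

A *solution* with bounded force $f$ is a map $u\in\bigcap_{p<\infty}W^{2,p}_{loc}$ with values in $K$ such that, almost everywhere,
$$\Delta U_k\le F_k,\quad\text{with equality on }\{v_k>0\}.$$
Equivalently, $f-\Delta u\in K^*$ and $\langle f-\Delta u,u\rangle=0$. By convexity, solutions are minimizers.

Conversely, for admissible $f$ the Dirichlet problem in a ball has a solution, which is therefore the unique minimizer. This is standard [CV, ARS]. One solves the convex penalized problem $\Delta U_k=F_k\min\{1,(1+v_k/\delta)^+\}$. By (2.1), $v_k$ is superharmonic where $v_k<-\delta$, so $v_k\ge-\delta$. Then one lets $\delta\to0$.

Since $\Delta v_k=0$ a.e. on $\{v_k=0\}$, a solution satisfies $\Delta u=P_{S(x)}f$ with $S(x)=\{k:v_k(x)>0\}$. For admissible $f$ it follows that $\Delta v_k\ge\lambda$ on $\{v_k>0\}$. The maximum principle then gives nondegeneracy:
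$$x\in\overline{\{v_k>0\}}\quad\Longrightarrow\quad\sup_{B_r(x)}v_k\ge\frac\lambda{2d}r^2.\tag{2.4}$$

If $u,\tilde u$ are solutions with forces $f,\tilde f$, then $w=u-\tilde u$ satisfies $\langle\Delta w,w\rangle\ge\langle f-\tilde f,w\rangle$. Thus
$$\Delta|w|\ge-|f-\tilde f|,\qquad\text{and}\qquad\Delta|w|^2\ge2|\nabla w|^2\ \text{ if }f=\tilde f.\tag{2.5}$$
We use three consequences.

* *Freezing.* Given a constant admissible $\bar f$, the solution $\bar u$ with force $\bar f$ and $\bar u=u$ on $\partial B_1$ satisfies $\|u-\bar u\|\le\|f-\bar f\|$.
* If $f$ is constant, difference quotients show that $|\partial_eu|$ is subharmonic and $\Delta|\partial_eu|^2\ge2|\nabla\partial_eu|^2$.
* If $f$ is constant and $h(x_d)$ is a solution, Caccioppoli's inequality and the mean value inequality give
$$\sup_{B_{3/4}}|\nabla'u|\le C\|u-h(x_d)\|,\qquad\nabla'=\nabla_{x'}.\tag{2.6}$$

Finally, let $w\ge0$ be subharmonic in $B_{3/4}$ and vanish for $x_d\le-s$, with $s\geq0$ small. Comparison with a harmonic function in a half-ball gives
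$$w\le C\,(\sup w)\,(x_d+s)^+\quad\text{in }B_{5/8}.\tag{2.7}$$

## 3. One-dimensional profiles

In §§3–4 the force $f$ is constant and admissible.

Given $\mathbf t\in\mathbb R^{N-1}$, put $S(s)=\{k:t_k<s\}$ and $P(s)=P_{S(s)}$. These projections increase from $0$ to $I$. They form the spectral family of a symmetric operator $T$ on $V$ with eigenvalues $t_k$. Define
$$h(s)=\tfrac12\big((s-T)^+\big)^2f,\qquad b=-Tf=\int_{\mathbb R}\big(P(s)f-1_{s>0}f\big)ds .$$
Then $h''=P(s)f$, and $h=0$ for $s\le\min t_k$. By (2.3), $h$ is a solution, and
$$\ell_k(h(s))=0\ \ (s\le t_k),\qquad\ell_k(h(s))\ge\tfrac\lambda2(s-t_k)^2\ \ (s\ge t_k).\tag{3.1}$$

For $0\le i<k<j\le N$, let $D_{ikj}(z)$ be the weighted average of $z_{i+1},\dots,z_k$ minus that of $z_{k+1},\dots,z_j$. Note that $D_{ikj}(f)\ge\lambda$. Let $\Pi$ be the nearest-point projection onto $K$.

**Lemma 3.1.** *The map $\mathbf t\mapsto b$ is a homeomorphism onto $V$. Writing $h=h_b$, we have*
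$$h_b(s)=\int_{-\infty}^s\Pi(\tau f+b)\,d\tau,\qquad t_k(b)=\max_{i<k<j}\frac{-D_{ikj}(b)}{D_{ikj}(f)}.\tag{3.2}$$

*Proof.* Recall that $q=\Pi z$ if and only if $q\in K$, $\mu=q-z\in K^*$ and $\langle\mu,q\rangle=0$. In that case $q=P_Sz$ for $S=\{k:\ell_k(q)>0\}$. We use a fact familiar from isotonic regression:
$$\ell_k(\Pi z)>0\iff D_{ikj}(z)>0\ \text{ for all }i<k<j.\tag{3.3}$$
Indeed, if $\ell_k(q)>0$ then $m_k(\mu)=0$, so $D_{ikj}(\mu)\le0<D_{ikj}(q)$. If $\ell_k(q)=0$, let $i+1,\dots,j$ be the maximal block containing $k$ on which $q$ is constant. Then $m_i(\mu)=m_j(\mu)=0$, so $D_{ikj}(\mu)\ge0=D_{ikj}(q)$. This proves (3.3).

Given $\mathbf t$, we have $h'(s)=(s-T)^+f\in K$ and
$$h'(s)-(sf+b)=(T-s)^+f=\int_s^\infty(f-P(\tau)f)\,d\tau\in K^*.$$
These two vectors are orthogonal, so $h'(s)=\Pi(sf+b)$. Since $\ell_k(h'(s))>0$ exactly when $s>t_k$, (3.3) gives (3.2).

Conversely, given $b$, define $\mathbf t$ by (3.2). By (3.3), $\Pi(sf+b)=P(s)(sf+b)$. This continuous function of $s$ has derivative $P(s)f$ except at the $t_k$, so it equals $(s-T)^+f$. Taking $s$ large gives $b=-Tf$. Both maps are continuous by their formulas. ∎

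In particular, $\max_k|t_k(b)|$ is comparable to $|b|$. Also
$$h_{\rho b}(\rho s)=\rho^2h_b(s)\ \ (\rho>0),\qquad h_b(s+s_0)=h_{b+s_0f}(s).$$
Define
$$E(b)=\int_{\mathbb R}\big(\Pi(\tau f+b)-1_{\tau>0}(\tau f+b)\big)d\tau=\tfrac12T^2f=-\tfrac12Tb .$$
The integrand is $O(|b|)$ and is supported in $|\tau|\le C|b|$. Therefore
$$|h_b(s)-h_0(s)-s^+b|\le C|b|^2,\qquad|E(b)-E(b')|\le C(|b|+|b'|)|b-b'|.\tag{3.4}$$

**Lemma 3.2 (key inequality).** *If $b\perp f$, then*
$$\langle E(b)-E(-b),b\rangle\le-c|b|^3,\qquad\text{and}\qquad t_k(b)+t_k(-b)\ge c|b|\ \text{ for every }k.$$

*Proof.* Both left sides are continuous in $(f,b)$ and positively homogeneous in $b$. By compactness it suffices to prove strict signs for $b\ne0$.

Let $T',P'$ correspond to $-b$. Then $(T+T')f=0$ and
$$\langle E(b)-E(-b),b\rangle=-\tfrac12\langle(T+T')b,b\rangle .$$

*The operator $T+T'$ is nonnegative.* For large $R$, the operator $R-T=\int_{-\infty}^RP(s)\,ds$ maps $K$ into $K$, and so does $R-T'$. Hence the symmetric operator $G=I-(T+T')/(2R)$ preserves $K$ and fixes the interior point $f$. Given $z\in V$, choose $M$ with $Mf\pm z\in K$. Then $Mf\pm G^jz\in K$ for all $j$, so $G^jz$ is bounded. Thus the eigenvalues of $G$ are at most $1$, which means $T+T'\ge0$.

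*Strictness.* Suppose $\langle(T+T')b,b\rangle=0$. Then $(T+T')b=0$, that is, $T^2f=T'^2f$. Let $t=t_k(b)$ and $t'$ be the least eigenvalues of $T$ and $T'$. Define $\xi\in V$ by $\ell_j(\xi)=\delta_{jk}$. Then $T\xi=t\xi$ and $\langle\cdot,\xi\rangle=m_k$. Since $(T'+t)^2f=(T-t)^2f$,
$$0=\langle(T'+t)^2f,\xi\rangle=\int(s+t)^2\,d\big[m_k(P'(s)f)\big].$$
The function $m_k(P'(s)f)$ is nondecreasing by (2.3). It has a positive jump at $t'$, because $P'(s)f\in K\setminus\{0\}$ for $s>t'$. Hence $t'=-t$.

The nonnegative operators $T-t$ and $T'-t'$ now have a sum that annihilates $f$. So $Tf=tf$ and $b=-tf$, contradicting $0\ne b\perp f$.

*Second inequality.* By (3.2), $t_k(b)+t_k(-b)$ is the oscillation of $D_{ikj}(b)/D_{ikj}(f)$ over $i,j$. If it vanishes, there is $s$ with $D_{ikj}(b-sf)=0$ for all $i<k<j$. Then $b-sf$ has equal components, so $b=sf$, again a contradiction. ∎

## 4. The boundary layer

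In this section $p=p_{e_d}$, and $u$ is a solution in $B_1$ with $\|u-p\|\le\varepsilon$, where $\varepsilon$ is below a universal constant.

**Lemma 4.1.** *There is a universal $C_0\ge1$ such that:*

* *$u=0$ in $B_{3/4}\cap\{x_d\le-C_0\varepsilon\}$;*
* *$|u-p|\le C\varepsilon(x_d+C_0\varepsilon)^+$ in $B_{5/8}$;*
* *$u-p$ is harmonic in $B_{5/8}\cap\{x_d>C_0\varepsilon\}$.*

*Proof.* Let $w=\max_kU_k/F_k$, so that $0\le w\le\frac12(x_d^+)^2+C'\varepsilon$. For $y\in B_{3/4}$ put $\kappa=33dC'\varepsilon$ and
$$\psi(x)=\tfrac12(1-\kappa)\big((x_d+\kappa)^+\big)^2+16C'\varepsilon|x-y|^2 .$$
Then $\Delta\psi<1$. Also $\psi\ge w$ on $\partial B_1$, because $(1-\kappa)(1+\kappa)^2\ge1$.

Suppose $w-\psi$ has a positive maximum at $x$, with $w(x)=U_k(x)/F_k$. By (2.2), $v_k(x)>0$. Then $U_k/F_k-\psi$ is strictly subharmonic near its maximum point $x$, which is impossible. So $w\le\psi$, and $u(y)=0$ if $y_d\le-\kappa$.

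Now (2.5) and (2.7) give $|u-p|\le C\varepsilon(x_d+\kappa)^+$ in $B_{5/8}$. Hence all $v_k$ are positive for $x_d>C_0\varepsilon$, and there $\Delta u=f$. ∎

**Lemma 4.2.** *There is a universal $L\ge8C_0$ with the following property. For $y\in\mathbb R^{d-1}$ with $|y|\le\frac14$, set*
$$\mathfrak b(y)=\partial_d(u-p)(y,L\varepsilon).$$
*Then $|\mathfrak b(y)|\le C\varepsilon$ and $|t_k(\mathfrak b(y))|\le L\varepsilon/8$. Moreover:*

**(a)** *If $|\nabla'u|\le\eta$ in $B_{3/4}$, then $|u-h_{\mathfrak b(y)}(x_d)|\le C\eta\varepsilon^2$ in $B_{L\varepsilon/2}((y,0))$. By (2.6), one can always take $\eta=C\varepsilon$.*

**(b)** *If $\|u-p-x_d^+(b+Ax')\|\le\gamma\le\varepsilon$ with $A$ linear, then $|\mathfrak b(y)-b-Ay|\le C\sqrt{\gamma\varepsilon}$.*

**(c)** *For $\psi\in C_c^\infty(B_{1/4})$,*
$$\int\Delta(u-p)\,x_d\,\psi\,dx=-\int E(\mathfrak b(y))\,\psi(y,0)\,dy+O(\varepsilon^3\|\psi\|_{C^2}).$$

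*Proof.* By (2.7), $|\nabla'u|\le C\eta(x_d+C_0\varepsilon)^+$ in $B_{5/8}$. Apply interior estimates to the harmonic functions $u-p$ and $\nabla'u$ on balls of radius $x_d/4$, and use $\partial_{dd}(u-p)=-\Delta_{x'}u$. This gives
$$|\nabla(u-p)|\le C\varepsilon,\qquad|D^2(u-p)|\le C\eta\qquad\text{in }B_{1/2}\cap\{x_d\ge2C_0\varepsilon\}.\tag{4.1}$$
These constants do not depend on $L$. We can therefore fix $L$ so that $|t_k(\mathfrak b)|\le L\varepsilon/8$.

(a) On $\{|x'|<2L,\ |x_d|<2L\}$ consider
$$w(x)=\big|\varepsilon^{-2}u((y,0)+\varepsilon x)-h_{\mathfrak b(y)/\varepsilon}(x_d)\big|.$$
This function is Lipschitz and subharmonic, vanishes for $x_d\le-L$, and satisfies $|\nabla'w|\le C\eta$. By (4.1) and the definition of $\mathfrak b(y)$, also $|\partial_dw|\le C\eta$ for $L\le x_d<2L$.

Let $\zeta(x')\ge0$ be a cutoff in $\{|x'|<2L\}$ that equals $1$ for $|x'|\le L$. Put $I(s)=\int\zeta(x')w(x',s)\,dx'$. In the sense of distributions,
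$$I''\ge\int\nabla\zeta\cdot\nabla'w\,dx'\ge-C\eta .$$
Since $I'\le C\eta$ on $(L,2L)$, it follows that $I'\le C\eta$ on $(-2L,2L)$. As $I(-L)=0$, we get $I\le C\eta$. The mean value inequality gives $w\le C\eta$ in $B_{L/2}$.

(b) The function $g=u-p-x_d^+(b+Ax')$ satisfies $|g|\le\gamma$ and $|\partial_{dd}g|\le C\varepsilon$ on the vertical segment of length $\frac18$ above $(y,L\varepsilon)$. Apply Taylor's formula with step $\frac18\sqrt{\gamma/\varepsilon}$.

(c) In $B_{1/4}$, both $\Delta(u-p)$ and $(h_{\mathfrak b(y)}-h_0)''(x_d)$ vanish for $|x_d|>L\varepsilon/8$. Choose $\zeta(s)$ equal to $s$ for $|s|\le L\varepsilon/8$, supported in $|s|<L\varepsilon/4$, and with $|\zeta^{(i)}|\le C\varepsilon^{1-i}$ for $i\le2$. The left side of (c) equals $\int(u-p)\,\Delta(\zeta(x_d)\psi)$.

The integrand is supported on a set of measure $O(\varepsilon)$. On that set,
$$u-p=O(\varepsilon^2),\qquad u=h_{\mathfrak b(x')}(x_d)+O(\varepsilon^3),\qquad\Delta(\zeta\psi)=\zeta''\psi(x',0)+O(\|\psi\|_{C^2}).$$
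Finally, for $b=\mathfrak b(x')$,
$$\int(h_b-h_0)\zeta''\,ds=\int\big(P(s)-1_{s>0}\big)f\,s\,ds=-\tfrac12T^2f=-E(b).\qquad∎$$

## 5. One step of the iteration

We return to Hölder forces, with $p_e$ and $E$ built from $f(0)$.

Fix a radial, radially nonincreasing $\varphi\in C_c^\infty(B_{1/4})$ that is constant near $0$ and has $\int\varphi=2$. For continuous $u$, define the $V$-valued bilinear form
$$Q(u)=\int u\,D^2\varphi=\int D^2u\,\varphi .$$
Then $Q(p_e)=f(0)\,e\otimes e$. If $\|u-p_e\|$ is small, the matrix $\langle f(0),Q(u)\rangle$ has a simple top eigenvalue, with a unit eigenvector $\nu=\nu(u)$ near $e$. Define
$$b=\int\partial_\nu(u-p_\nu)\,\varphi,\qquad Ax=Q(u)[\nu,\ x-(x\cdot\nu)\nu].$$
Since $\nu$ is an eigenvector, $A$ takes values in $f(0)^\perp$. Using the Hilbert–Schmidt norm for $A$, put
$$a=|A|,\quad\beta=|b|,\quad\gamma=\|u-p_\nu-(x\cdot\nu)^+(b+Ax)\|+[f]^{1/3},\quad\varepsilon=a+\beta+\gamma .$$

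The parameters $\nu,b,A$ are Lipschitz functions of $u$ in the sup norm. Let $b_*,A_*$ be small, with $A_*e=0$ and $A_*$ valued in $f(0)^\perp$. Direct computation shows that $u_*=p_e+(x\cdot e)^+(b_*+A_*x)$ has parameters exactly $e,b_*,A_*$. Hence
$$|\nu-e|+|b-b_*|+|A-A_*|\le C\|u-u_*\|,\qquad\gamma\le C\|u-u_*\|+[f]^{1/3}.\tag{5.1}$$

**Proposition 5.1.** *There is a universal $\theta\in(0,\frac14)$ with the following property. Let $u$ be a solution in $B_1$ with $\varepsilon$ small. Then*
$$|u-p_\nu-(x\cdot\nu)^+(b+Ax)|\le C\gamma|x|^3+C\varepsilon^2\quad\text{in }B_{1/4}.\tag{5.2}$$
*The parameters of $u_\theta$, marked by primes, satisfy $\varepsilon'\le C\varepsilon$ and*
$$\gamma'\le\tfrac12\gamma+C\varepsilon^2,\tag{5.3}$$
$$|\nu'-\nu|+|a'-a|\le C\varepsilon^2,\tag{5.4}$$
$$a'\le a-ca^2+C(\beta+\gamma)^2.\tag{5.5}$$

*Proof.* Rotate so that $\nu=e_d$, and write $p=p_{e_d}$. Freeze the force at $f(0)$ to obtain $\bar u$ with $\|u-\bar u\|\le[f]\le\varepsilon^3$. Then $g=\bar u-p-x_d^+(b+Ax)$ satisfies $\|g\|\le\gamma$. Also $\|\bar u-p\|\le\varepsilon$, so §4 applies to $\bar u$.

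*Step 1: the remainder.* By Lemma 4.1, in $B_{5/8}$ the function $g$ is harmonic for $x_d>C_0\varepsilon$ and is $O(\varepsilon^2)$ for $x_d\le C_0\varepsilon$.

Let $w$ be harmonic in $B_{1/2}\cap\{x_d>0\}$, equal to $0$ on the flat boundary and to $g(\cdot+C_0\varepsilon e_d)$ on the curved boundary. Extend $w$ oddly. Then $|w|\le\gamma$, and so $|\nabla w|\le C\gamma$ in $B_{1/4}$. Together with the maximum principle, this gives
$$g=w\,1_{x_d>0}+O(\varepsilon^2)\quad\text{in }B_{1/4}.$$
By the definitions of $b$ and $A$, the moments $\int\partial_dg\,\varphi$ and $\int\partial_{id}g\,\varphi$ ($i<d$) are $O(\varepsilon^3)$. By the mean value property, the same moments of $w1_{x_d>0}$ are $\partial_dw(0)$ and $\partial_{id}w(0)$. These derivatives are therefore $O(\varepsilon^2)$. Since $w$ is odd in $x_d$, Taylor's formula gives (5.2).

Now apply (5.1) to $u_\theta$ with $b_*=b/\theta$ and $A_*=A$:
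$$\gamma'\le(C\theta+\theta^{\alpha/3})\gamma+C\theta^{-2}\varepsilon^2,$$
where $C$ does not depend on $\theta$. Fix $\theta$ so that (5.3) holds. The bound $\varepsilon'\le C\varepsilon$ also follows from (5.1).

*Step 2: the change of $A$.* Let $\Phi(x)=\int_{|x|}^\infty t\varphi(t)\,dt$. Then $\nabla\Phi=-x\varphi$. For $i<d$ we have $\partial_{id}\Phi=x_ix_d\chi_0$, where $\chi_0=-\varphi'(|x|)/|x|\ge0$. For any $H\in W^{2,2}_{loc}$, integration by parts gives
$$s\frac d{ds}\int(\partial_{id}H)(sx)\,\varphi\,dx=\int(\partial_{id}H)(sx)\,\Delta\Phi\,dx=\int(\Delta H)(sx)\,x_ix_d\,\chi_0\,dx .$$
Integrating over $s\in[\theta,1]$ yields
$$Q(H)_{id}-Q(H_\theta)_{id}=\int\Delta H\,x_ix_d\,\chi\,dx,\qquad\chi(x)=\int_\theta^1s^{-d-3}\chi_0(x/s)\,ds.$$
Here $\chi\in C_c^\infty(B_{1/4})$ is radial, nonnegative and not identically zero. Take $H=\bar u-p$ and use Lemma 4.2(c):
$$Q(u_\theta)_{id}=Ae_i+\int E(\mathfrak b(y))\,y_i\,\chi(y,0)\,dy+O(\varepsilon^3).\tag{5.6}$$

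The integral is $O(\varepsilon^2)$ and $Ae_i\perp f(0)$. So $e_d$ is an eigenvector of $\langle f(0),Q(u_\theta)\rangle$ up to an error $O(\varepsilon^2)$. The spectral gap gives $|\nu'-e_d|\le C\varepsilon^2$.

The map $A'$ involves only the component of $Q(u_\theta)$ in $f(0)^\perp$, and this component is $O(\varepsilon)$. Replacing $\nu'$ by $e_d$ in that expression therefore costs $O(\varepsilon^3)$. Hence (5.6) gives (5.4), and also
$$a'^2=a^2+2\int\langle E(\mathfrak b(y)),Ay\rangle\,\chi(y,0)\,dy+O(\varepsilon^4).\tag{5.7}$$

*Step 3: the sign.* Symmetrize under $y\mapsto-y$ and apply Lemma 3.2:
$$2\int\langle E(Ay),Ay\rangle\chi=\int\langle E(Ay)-E(-Ay),Ay\rangle\chi\le-c\int|Ay|^3\chi\le-ca^3 .$$
By Lemma 4.2(b), (3.4) and (5.7),
$$a'^2\le a^2-ca^3+Ca\varepsilon(\beta+\sqrt{\gamma\varepsilon})+C\varepsilon^4 .$$
This proves (5.5) when $\beta+\gamma\le\delta_0a$, for a small universal $\delta_0$. Otherwise $\varepsilon\le C(\beta+\gamma)$, and (5.5) follows from (5.4). ∎

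## 6. Proof of Theorem 1

To argue by induction on $N$ we enlarge the class of profiles. A solution in $B_1$ is **$\eta$-flat in direction $e$** if there are a constant admissible $\bar f$ and a *slope* $b\in V$ such that
$$\|f-\bar f\|\le\eta^3,\qquad[f]\le\eta^3,\qquad\|u-h_b(x\cdot e)\|\le\eta,$$
where $h_b$ is built from $\bar f$. In that case $4u(x_0+\cdot/2)$ is $4\eta$-flat in the same direction for every $|x_0|\le\frac12$.

Two linear operations lower the number of membranes.

* *Cutting.* If $v_j>0$ in a ball, keep only the membranes $1,\dots,j$, or only $j+1,\dots,N$, and subtract their weighted average.
* *Merging.* If $v_j=0$ in a ball, replace membranes $j$ and $j+1$ by their weighted average, with weight $\omega_j+\omega_{j+1}$.

Applied to $u$ and $f$, each operation gives a solution with admissible force in that ball. Only finitely many systems of weights can arise, so constants remain universal.

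Fix $k$. A **reduction at scale $\rho$** is a solution in $B_1$ obtained from $u_\rho$ by one such operation with $j\ne k$, keeping the gap $v_k$. If a reduction exists, then $N\ge3$ and $0\notin\Gamma_j$.

**Lemma 6.1.** *There is a universal $M$ with the following property. Let $u$ be $\eta$-flat in direction $e$, with $\eta>0$ small, $|b|\ge M\eta$ and $0\in\Gamma_k$. Then there is a reduction at a scale $\rho\in[c\eta,1]$ that is $C\eta$-flat in direction $e$.*

*Proof.* Take $e=e_d$.

*Case 1: $|b|\ge b_0$, where $b_0>0$ is any fixed number.* In this case constants may depend on $b_0$. Choose $j$ with $|t_j(b)|$ maximal. Then $|t_j|\ge2\rho$ for a fixed $\rho=\rho(b_0)\le\frac14$.

If $t_j<0$, then $v_j>0$ in $B_\rho$ by (3.1). If $t_j>0$, then $v_j\le C\eta$ in $B_{2\rho}$, so $v_j=0$ in $B_\rho$ by (2.4). In both cases $j\ne k$. We cut or merge at $j$ accordingly, and call this linear map $\pi$.

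Let hats denote the objects of the reduced problem, with the retained thresholds $t_i$. Then
$$\pi P_{S(s)}\bar f=\hat P_{\hat S(s)}\pi\bar f\qquad\text{for all }s\le\rho .$$
Indeed, when we cut, $t_j$ is the least threshold, so $S(s)$ is empty or contains $j$. When we merge, $j\notin S(s)$. Thus $\pi h_b$ agrees on $(-\infty,\rho]$ with a profile of the reduced problem, and $\pi u_\rho$ is $C\eta$-flat.

*Case 2: $M\eta\le|b|\le b_0$.* Freeze the force at $\bar f$, and write $p=h_0(x_d)$. Then $\|\bar u-h_b\|\le2\eta$, and $|\nabla'\bar u|\le C\eta$ in $B_{3/4}$ by (2.6). Put $\varepsilon=C|b|$, with $C$ chosen so that $\|\bar u-p\|\le\varepsilon$ and $|t_i(b)|\le\varepsilon$ for all $i$. Fix $b_0$ small enough that §4 applies.

By (2.7), $|\bar u-h_b|\le C\eta(x_d+C_0\varepsilon)^+$ in $B_{5/8}$. Moreover $\bar u-h_b$ is harmonic there for $x_d>C_0\varepsilon$. The gradient estimate at $(0,L\varepsilon)$ gives $|\mathfrak b(0)-b|\le C\eta\le|b|/2$, provided $M$ is large. By Lemma 4.2(a),
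$$\|u_\varepsilon-h_{\mathfrak b(0)/\varepsilon}(x_d)\|\le C\eta+\eta^3\varepsilon^{-2}\le C\eta .$$
So $u_\varepsilon$ is $C\eta$-flat, with slope bounded below by a universal constant. Apply Case 1 to $u_\varepsilon$. ∎

**Proposition 6.2.** *Let $u$ be $\eta$-flat in direction $e$, with $\eta$ small and $0\in\Gamma_k$. Then one of the following holds.*

* **(A)** *There is $\nu$ with $|\nu-e|\le C\eta$ and $\|u_r-p_\nu\|\le C\sigma_\eta(r)$ for all $r\le1$. In this case set $\rho=0$.*
* **(B)** *There is a reduction at some scale $\rho>0$ that is $C\sigma_\eta(\rho)$-flat in a direction $\nu$ with $|\nu-e|\le C\eta$.*

*In both cases, for each $r\in(\rho,1]$ there is $R\in[r,1]$ such that $u_R$ is $C\sigma_\eta(r)$-flat.*

*Proof.* Since $\log(1/t)\le1/t$, we have for $\rho\le R$
$$t\le C\sigma_\eta(R)\ \text{ and }\ \rho\ge ctR\quad\Longrightarrow\quad t\le C'\sigma_\eta(\rho).\tag{6.1}$$
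If $|b|\ge M\eta$, Lemma 6.1 and (6.1) give (B), and the last assertion holds with $R=1$.

Otherwise $\|u-p_e\|\le C\eta$. Let $\nu_j,b_j,a_j,\beta_j,\gamma_j,\varepsilon_j$ be the parameters of $u_{\theta^j}$. By (5.1), $\varepsilon_0+|\nu_0-e|\le C\eta$.

Put $Y_j=a_j+\kappa\gamma_j$, with $\kappa\le1$ a small universal constant. While $\varepsilon_j$ is small, (5.3) and (5.5) give
$$Y_{j+1}\le Y_j-\tfrac c2a_j^2-\tfrac\kappa2\gamma_j+C\gamma_j^2+C\beta_j^2\le Y_j-2c_1Y_j^2+C\beta_j^2 .$$
Fix $\delta\le1$ with $C\delta^2\le c_1$. Let $J\le\infty$ be the first index with $\beta_J>\delta Y_J$.

For $j<J$ we have $\varepsilon_j\le CY_j$ and $Y_{j+1}\le Y_j-c_1Y_j^2$. In particular smallness persists, and $Y_j\le C(\eta^{-1}+j)^{-1}$. Using $\varepsilon_{j+1}\le C\varepsilon_j$ and summing (5.4), we obtain
$$\varepsilon_i+|\nu_j-\nu_i|\le C\sigma_\eta(\theta^i)\qquad(i\le j\le J).\tag{6.2}$$
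Each $u_{\theta^j}$ is $\varepsilon_j$-flat. This proves the last assertion for $r\ge\theta^J$. If $J=\infty$, then (6.2) gives (A).

Suppose $J<\infty$, and write $\varepsilon=\varepsilon_J>0$. Then $|b_J|\ge c_2\varepsilon$. By (5.2) and (3.4), for $\sqrt\varepsilon\le s\le\frac14$,
$$\|u_{s\theta^J}-h_{b_J/s}(x\cdot\nu_J)\|\le C\varepsilon+C\varepsilon^2s^{-2}\le C_2\varepsilon,$$
where $C_2\ge1$ does not depend on $s$. Fix a universal $s$ with $c_2/s\ge MC_2$. Lemma 6.1 then applies to $u_{s\theta^J}$. It gives a reduction of $u$ at a scale $\rho\ge c\varepsilon\theta^J$ that is $C\varepsilon$-flat in direction $\nu_J$.

By (6.1) and (6.2), $\varepsilon\le C\sigma_\eta(\rho)$. This proves (B). For $\rho<r\le\theta^J$, take $R=\theta^J$. ∎

*Proof of Theorem 1.* Call a unit vector $\mathbf n(x)$ the *normal* at $x\in\Gamma_k$ if, for every $s>0$ and all $z$ close enough to $x$,
$$v_k(z)>0\ \text{ when }(z-x)\cdot\mathbf n>s|z-x|,\qquad v_k(z)=0\ \text{ when }(z-x)\cdot\mathbf n<-s|z-x|.$$
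We prove two claims by induction on $N$, for solutions that are $\eta$-flat in direction $e$ with $\eta$ small.

1. Every $x\in\Gamma_k\cap\overline B_{1/2}$ has a normal, and $|\mathbf n(x)-e|\le C\eta$.
2. For two such points, $|\mathbf n(x)-\mathbf n(z)|\le C\sigma_\eta(|x-z|)$.

For $N=2$, alternative (B) cannot occur, so the following argument also covers the base case.

For claim 1, recentre at $x$ and apply Proposition 6.2. In case (A), $\nu$ is the normal, by (2.4). In case (B), apply the induction hypothesis to the reduction.

For claim 2, we may assume by claim 1 that $|x-z|$ is small. Recentre so that $x=0$, and put $r=2|z|$. If $r>\rho$, apply claim 1 to the $C\sigma_\eta(r)$-flat solution $u_R$ at the points $0$ and $z/R$. If $r\le\rho$, apply the induction hypothesis to the reduction:
$$|\mathbf n(0)-\mathbf n(z)|\le\frac C{\sigma_\eta(\rho)^{-1}+\log(\rho/|z|)}=C\sigma_\eta(|z|).$$
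This proves both claims.

Now let $u$ be as in Theorem 1. By (2.4), in $B_{1/2}$ we have $v_k=0$ for $x_d<-C\sqrt\eta$. We also have $v_k>0$ for $x_d>C\sqrt\eta$. By claim 1, whenever an upward vertical segment in $Z$ meets $\Gamma_k$, it passes from the interior of $\{v_k=0\}$ into $\{v_k>0\}$. Hence each full vertical segment of $Z$ meets $\Gamma_k$ exactly once.

The resulting function $g_k$ is bounded and has closed graph, so it is continuous. It is then differentiable, with $\nabla g_k=-\mathbf n'/\mathbf n_d$. The two claims give the stated estimates.

At a point of $\bigcap_k\Gamma_k$ no reduction exists, so (A) holds. This is the last statement of the theorem. ∎

## 7. Proof of Theorem 2

We first record a consequence of (2.4) and (3.1). Suppose that $|u-h_b(x_d)|\le C\varepsilon^3$ in $B_{L\varepsilon/2}((y,0))$ and $|t_k(b)|\le L\varepsilon/8$. Then
$$\Gamma_k\text{ meets }\{(y,s):|s|\le L\varepsilon/4\},\text{ and only at heights }s=t_k(b)+O(\varepsilon^{3/2}).\tag{7.1}$$

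**The dichotomy.** After rescaling, the iteration in Proposition 6.2 applies at $0$. Since no reduction exists, $J=\infty$. Thus $\beta_j\le a_j+\gamma_j$ for all $j$, and $\varepsilon_j\le C/j$.

If $a_j\le\gamma_j$ for all $j$, then (5.3) gives $\gamma_{j+1}\le\frac34\gamma_j$. So $\varepsilon_j$ decays geometrically, and (F) holds.

Otherwise $\gamma_j<a_j$ for some $j$. Then $\varepsilon_j\le4a_j$, and (5.3)–(5.4) give
$$a_{j+1}\ge a_j-Ca_j^2>\gamma_{j+1}.$$
These inequalities therefore persist, and $a_j\ge c/j$ for large $j$. By (5.1), $\|u_{\theta^j}-p_\nu\|\ge c/j$. This gives the first part of (S). By (5.3), also $\gamma_j\le C/j^2\le C\varepsilon_j^2$ for large $j$.

Consider $u_{\theta^j}$ for large $j$, in coordinates where $\nu_j=e_d$, and drop the index $j$. After freezing, Lemma 4.2(a) shows that (7.1) holds with slope $\mathfrak b(y)$. Every $\Gamma_k$ contains $0$, so $\mathfrak b(0)=O(\varepsilon^{3/2})$. Lemma 4.2(b) then gives $\mathfrak b(y)=Ay+O(\varepsilon^{3/2})$.

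Choose $y$ with $|y|=\frac14$ and $|Ay|\ge ca$. For each $k$, the $k$th free boundary of $u_{\theta^j}$ contains two points
$$x^\pm=\big(\pm y,\ t_k(\pm Ay)+O(\varepsilon^{3/2})\big).$$
By Lemma 3.2, $x^++x^-=se_d$ with $s\ge ca$. Since $e_d\cdot\nu\ge\frac12$, one of these points satisfies $x^\pm\cdot\nu\ge c/j$. Rescaling completes the proof of (S).

**Existence of case (S).** Let $N\ge3$ and let $f$ be constant. Fix a unit vector $q\in V$ with $q\perp f$, and a small $\varrho>0$. For $|b|\le\varrho$ put
$$\Psi^b(x)=h_{b+\varrho x_1q}(x_d).$$
By (3.2) and (3.3), $\partial_sh_b=\Pi(sf+b)$ and $D_bh_b(s)=\int_{-\infty}^sP(\tau)\,d\tau$. Both are Lipschitz in $(s,b)$, since the $t_k(b)$ are Lipschitz. Hence $\Psi^b$ is a $C^{1,1}$ solution with force $f+\partial_{11}\Psi^b=f+O(\varrho^2)$.

Let $u^b$ be the solution with force $f$ that equals $\Psi^b$ on $\partial B_1$. By (2.5) and (3.4),
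$$u^b=p_{e_d}+x_d^+(b+\varrho x_1q)+O(\varrho^2).$$
By (5.1), $\gamma(u^b)\le C\varrho^2<a(u^b)$. Theorem 1 provides graphs $g_k^b$. Lemma 4.2(a), (b) and (7.1) give
$$g_k^b(0)=t_k(b)+O(\varrho^{3/2}).$$
By (2.5), $u^b$ depends continuously on $b$ in the sup norm. By (2.4) and the graph property, $g_k^b(0)$ is then continuous in $b$.

Thus the continuous map $\mathbf t\mapsto\big(t_k-g_k^{b(\mathbf t)}(0)\big)_k$ sends the cube $\{\max|t_k|\le\varrho/|f|\}$ into itself. Brouwer's theorem gives $b$ with $g_k^b(0)=0$ for all $k$. For this solution the origin is regular and $\gamma_0<a_0$, so (S) holds. ∎

## 8. Homogeneous solutions

### Proof of Theorem 3

*Blow-up.* We have $v_k\ge0$, $v_k(0)=0$ and $|\Delta v_k|\le C$. Harnack's inequality gives $|u|\le C|x|^2$ near $0$, so the $u_r$ are precompact in $C^1_{loc}$. Following [W, SY1], let
$$W(r)=\int_{B_1}\Big(\tfrac12|\nabla u_r|^2+\langle f(0),u_r\rangle\Big)-\int_{\partial B_1}|u_r|^2,\qquad z_r=x\cdot\nabla u_r-2u_r .$$
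Since $z_r(x)\in V_{S(rx)}$, it is orthogonal to $f(rx)-\Delta u_r$. Therefore
$$rW'(r)=\int_{\partial B_1}|z_r|^2+\int_{B_1}\langle f(0)-\Delta u_r,z_r\rangle\ge\int_{\partial B_1}|z_r|^2-Cr^\alpha .$$
As $W$ is bounded, every blow-up is 2-homogeneous.

Assume that $\{u=0\}$ has positive upper density at $0$. Then some blow-up, which we again call $u$, has a zero set $\Lambda$ of positive measure. Its force is the constant $f=f(0)$. By (2.4), no $v_k$ vanishes identically. We show that $u=p_\nu$ for some $\nu$.

*Each $U_k$ is convex.* Fix $y$ and set
$$X(x)=2u(x)-u(x+y)-u(x-y),\qquad w=\max\Big\{0,\ \max_k\frac{m_k(X)}{F_k}\Big\}.$$
Suppose $w(x)=m_k(X(x))/F_k>0$. By (2.2), $\ell_k(X(x))>0$, so $v_k(x)>0$. Hence $\Delta m_k(X)\ge0$ near $x$. It follows that $w$ is subharmonic.

By homogeneity, the averages of $|D^2u|$ over the balls $B_R$ do not depend on $R$. The mean value inequality on large balls then shows that $w$ is bounded. Since $w=0$ on the cone $\Lambda$, the same inequality gives
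$$\sup w\le\big(1-|\Lambda\cap B_1|/|B_1|\big)\sup w .$$
So $w=0$, and each $U_k$ is convex.

*$\Lambda$ is a half-space.* The set $\Lambda=\{U_1=0\}$ is a convex cone with nonempty interior, and $\Lambda\neq\mathbb R^d$. Choose $z\in\partial\Lambda$ at which its tangent cone is a half-space $\{x\cdot\nu\le0\}$.

By convexity, $U_k(x+tz)$ is nonincreasing in $t$. Thus $u(x+tz)=t^2u(z+x/t)$ converges, as $t\to\infty$, to a 2-homogeneous solution $u^*$ with convex $U_k^*\le U_k$. This solution vanishes on $\{x\cdot\nu\le0\}$, and it is nonzero by (2.4).

A convex function that vanishes on a hyperplane depends only on the normal variable. Hence $u^*=\frac12((x\cdot\nu)^+)^2q$ with $q\in K\setminus\{0\}$. Take $k$ with $\ell_k(q)>0$, so that $m_k(q)=F_k$. In $\{x\cdot\nu>0\}$ the function $U_k-U_k^*$ is nonnegative, superharmonic and $O(|x|^2)$. By Hopf's lemma it vanishes there.

So $\Lambda$ contains $\nu^\perp$ but not $\nu$. Being a convex cone with interior, it equals $\{x\cdot\nu\le0\}$. As before, $u=\frac12((x\cdot\nu)^+)^2q'$ for some $q'$. All $\ell_j(q')$ are positive, so $q'=f$. ∎

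### Proof of Theorem 4

We first prove a statement for every $N$: *a 2-homogeneous solution with constant force, all of whose contact sets $\{v_k=0\}$ have positive measure, depends on at most $N-1$ variables.*

The linear map $e\mapsto\int_{\partial B_1}\partial_eu\in V$ has a kernel of codimension at most $N-1$. For $e$ in this kernel let $w=\partial_eu$, which is 1-homogeneous. Testing $\Delta|w|^2\ge2|\nabla w|^2$ against a radial function gives
$$\int_{\partial B_1}|\nabla_{\tan}w|^2\le(d-1)\int_{\partial B_1}|w|^2 .$$
Since $w$ has mean zero, equality holds in the spherical Poincaré inequality. So $w$ is linear. Each $\ell_k(w)$ vanishes on $\{v_k=0\}$, which has positive measure. Hence $w=0$, and the statement follows.

Now let $N=3$. If both contact sets have positive measure, then $u$ depends on at most two variables. By the planar classification of [SY1], every such solution is of one of the four types.

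Otherwise, by symmetry, we may assume that $\{v_2=0\}$ is null. Then $\Delta U_2=1$, so $-u_3=U_2=\frac12x\cdot Bx$ for a symmetric matrix $B$ of trace $1$. The gap $v_1=2U_1-U_2$ is a 2-homogeneous solution of $\Delta v_1=1_{\{v_1>0\}}$. By Caffarelli's classification [C], $v_1$ is either a quadratic polynomial or $\frac12((x\cdot e)^+)^2$.

In the first case $u$ is a parabola solution. In the second, $u_1=\frac14((x\cdot e)^+)^2+\frac14x\cdot Bx$, and $u$ is a hybrid solution. ∎
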